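\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}

\title{The Brill--Noether theorem for curves on surfaces of positive Kodaira dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a general curve of large degree on any smooth surface of positive Kodaira dimension carries a $g^r_d$ with semistable Lazarsfeld--Mukai bundle if and only if the Brill--Noether number is nonnegative. In all degrees up to $g-O(\sqrt g)$, the complete series of this kind have the expected dimension and generically satisfy Petri's condition. In particular, on a very general complete intersection curve cut on a surface of general type by a form of large degree $m$, every map to $\PP^1$ of degree less than $(g+2)/2$ is given by forms of degree less than $m/2$. This bound is sharp.
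\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g$. A $g^r_d$ on $C$ consists of a line bundle $A$ of degree $d$ and a subspace $V\subset H^0(A)$ of dimension $r+1$. When $C$ has general moduli, it carries a $g^r_d$ exactly when
$$\rho=g-(r+1)(g-d+r)\ \geq\ 0.$$
These series then form a smooth variety of dimension $\rho$, because the \emph{Petri map} $V\otimes H^0(K_C\otimes A^{-1})\to H^0(K_C)$ is injective \cite{ACGH}. A curve given by equations usually has many more series than this, and one would like to know whether the ambient variety accounts for all of the excess.

For complete intersections this question has been studied in low degree. Extending results of Noether, Ciliberto--Lazarsfeld and Basili, Hotchkiss, Lau and Ullery \cite{HLU} showed that if $C\subset\PP^N$ has type $(a_1,\dots,a_{N-1})$ with $4\le a_1<a_2\le\cdots\le a_{N-1}$, then every map $C\to\PP^r$ with $r<N$ and of degree less than $\deg C$ is a linear projection. Like Lazarsfeld's earlier gonality bound \cite{Laz2}, their proof places $C$ on a surface $S$ and shows that a vector bundle on $S$ is unstable.

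To describe the reach of this method, fix a very ample divisor $H$ on a smooth surface $S$, and let $C\in|mH|$ be smooth. The \emph{Lazarsfeld--Mukai bundle} $E$ of a base point free series is defined by
$$0\to E^\vee\to V\otimes\OO_S\to A\to0 .$$
We call a series \emph{semistable} if it is base point free and $E$ is slope semistable with respect to $H$. A destabilizing subsheaf of $E^\vee$ is a system of linear relations among the coordinates of $C\to\PP^r$, with coefficients of small degree on $S$. For instance, a pencil is unstable exactly when it is cut out by curves on $S$ of less than half the degree of $C$ (Lemma \ref{pencil}). So the unstable series are the ones that the surface explains. The basic result is the following.

\begin{thm}[Bogomolov's inequality; cf. \cite{Rei,Laz2}]\label{bog}
If $C$ carries a semistable $g^r_d$, then $d\ge \frac{r}{2(r+1)}\,C^2$.
\end{thm}

Above this bound, much is known when $K_S$ is trivial or negative. Lazarsfeld \cite{Laz1} proved the Brill--Noether--Petri theorem for general primitive curves on general K3 surfaces, and other curves on K3 surfaces were studied in \cite{DM,AF,LC}. There are also results for abelian surfaces \cite{KLM,BL}, for the plane and Hirzebruch surfaces \cite{LV}, and for regular surfaces with $-K_S|_C$ effective \cite{GK}. When $K_S$ is positive, both $E$ and its sections can be obstructed, and these methods do not apply. Our main result is that in this case the semistable series obey the classical Brill--Noether theorem, with exactly the classical threshold.

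\begin{thm}\label{A}
Let $S$ be a smooth projective surface, $H$ a very ample divisor with $K_S\cdot H>0$, and $r\ge1$. There are constants $m_0$ and $c$ such that the following holds for every $m\ge m_0$, every $d$, and a general curve $C\in|mH|$.
\begin{enumerate}
\item $C$ carries a semistable $g^r_d$ if and only if $\rho\ge0$.
\item If $\rho\geq 0$ and $d\le g-cm$, then the complete semistable $g^r_d$'s on $C$ form a nonempty, generically reduced scheme of pure dimension $\rho$. The Petri map is injective at the general point of each component.
\end{enumerate}
\end{thm}

\begin{rem}
The condition $K_S\cdot H>0$ holds for every $H$ when $S$ has positive Kodaira dimension. Nothing is assumed about the Picard group or the irregularity. If $K_S\cdot H<0$, then (1) is false, by Theorem \ref{bog} and formula \eqref{num}. Since $g$ is quadratic in $m$, part (2) covers all but $O(\sqrt g)$ of the degrees $d\le g$.
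\end{rem}

We also determine how many curves carry a semistable series when $\rho$ is negative, down to within a constant of the bound in Theorem \ref{bog}.

\begin{thm}\label{B}
In the setting of Theorem \ref{A}, suppose that $\frac{r}{2(r+1)}m^2H^2+c\le d\le g-cm$. Then the complete semistable $g^r_d$'s on smooth members of $|mH|$ form an irreducible, generically smooth family of dimension $\dim|mH|+\rho$. The Petri map has maximal rank at its general point, and its image in $|mH|$ has codimension exactly $\max\{0,-\rho\}$.
\end{thm}

For complete intersections we obtain the following description of pencils. It extends the range $d<\deg C$ of \cite{HLU} to all degrees, when the last defining equation has large degree.

\begin{cor}\label{C}
Fix $a_1,\dots,a_{N-2}\ge2$ with $\sum a_i\ge N+2$, and put $\delta=\prod a_i$. For $m\gg0$, let $C\subset\PP^N$ be a very general complete intersection curve of type $(a_1,\dots,a_{N-2},m)$.
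\begin{enumerate}
\item Every nonconstant morphism $C\to\PP^1$ of degree $d<(g+2)/2$ is given by two forms of some degree $j<m/2$, with $j(m-j)\delta\le d\le jm\delta$.
\item For every $d\ge(g+2)/2$, some morphism $C\to\PP^1$ of degree $d$ is not given by forms of degree less than $m/2$.
\item Let $d\le g+1$, and let $Z$ be a component of $W^1_d(C)$ whose general member is base point free. Either that member is given by forms as in (1), or $Z$ is generically reduced of dimension $\rho$.
\end{enumerate}
\end{cor}

\begin{rem}
We do not compute $m_0$. In particular, the results say nothing about complete intersections whose degrees are all comparable. Nor do we classify the families of unstable series.
\end{rem}

The main difficulty is that $H^1(E)$ can be nonzero, so that a bundle with too many sections might produce too many curves. We exclude this with a cohomology bound for families of sheaves that is uniform in the twist. It is proved by passing to the boundary of the moduli space and taking double duals, following O'Grady \cite{OG}. Existence needs a separate argument, because the series supplied by the classical existence theorem might all be unstable. We start from determinantal curves, add base points, and smooth them. The smoothing of sheaves is in the spirit of Artamkin \cite{Art}, and the last step is a Terracini-type computation.

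Section 2 collects the facts about $E$ that we need. Section 3 contains the cohomology bound, and Section 4 uses it to bound families of semistable series. In Section 5 we construct such series. The results stated above are deduced in Section 6.

We work over $\CC$ and write
$$n=r+1,\qquad \delta=H^2,\qquad \kappa=K_S\cdot H>0.$$
Stability means slope stability unless stated otherwise. Constants, including those implied by $O(\cdot)$, depend only on $(S,H,r)$, and $m$ is always assumed to be large.

\section{The semistability condition}

Let $U\subset|mH|$ be the set of smooth curves. Its members have genus $g=1+(\delta m^2+\kappa m)/2$. Let $\G_d\to U$ be the relative scheme of $g^r_d$'s and $\G^{ss}_d$ the open set of semistable ones. Universal families exist \'etale locally, which is all we use. By the determinantal construction \cite[IV.3]{ACGH}, every component of $\G_d$ has dimension at least $\dim U+\rho$. For $\ell=(C,A,V)\in\G_d$, let $p(\ell)$ be the dimension of the kernel of the Petri map. The fiber of $\G_d\to U$ has a tangent space of dimension $\rho+p(\ell)$ at $\ell$ \cite[IV.4]{ACGH}.

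Put $B=A^{-1}(m)$. Since $\Ext^1_S(B,\OO_S)=H^0(A)$, the space $V$ determines an extension
$$0\to V^\vee\otimes\OO_S\to E_\ell\to B\to0 .$$
These sheaves vary in flat families, and $E_\ell$ is the Lazarsfeld--Mukai bundle when $\ell$ is base point free. For an effective divisor $D$ on $C$, write $\ell+D=(C,A(D),V)$. Then
\begin{equation}\label{base}
E_{\ell+D}=\ker(E_\ell\to B|_D).
\end{equation}
Conversely, let $E$ be a bundle of rank $n$ with $\det E=\OO_S(m)$ and $H^0(E^\vee)=0$. A map $\Phi:\OO_S^n\to E$ whose determinant defines a smooth curve comes from a unique base point free series, with $A=\coker\Phi^\vee$. This also works in families.

For a sheaf of rank $n$, let $\Delta=2nc_2-(n-1)c_1^2$ and $e(\Delta)=\Delta-(n^2-1)\chi(\OO_S)$. With the subscript $0$ denoting traceless parts, Riemann--Roch gives $\ext^1_0-\ext^0_0-\ext^2_0=e(\Delta)$ for the self-extensions of the sheaf. For $E=E_\ell$ we have $c_1=mH$ and $c_2=d$, so $\Delta=2nd-r\delta m^2$ and
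\begin{equation}\label{num}
\begin{gathered}
\rho=\tfrac12(\Delta-r\kappa m)-(n^2-1),\qquad \chi(E)=g-d-\kappa m+n\chi(\OO_S)-1,\\
\dim U+\rho=e(\Delta)+n\bigl(\chi(E)-n\bigr).
\end{gathered}
\end{equation}
If $E$ is semistable, then $H^2(E)=0$, since $m$ is large.

\begin{lem}\label{tangent}
Let $\ell$ be base point free and $E=E_\ell$. The kernel of the Kodaira--Spencer map $T_\ell\G_d\to\Ext^1(E,E)_0$ has dimension at most $n(h^0(E)-n)$. If $E$ is stable, $H^1(E)=0$ and $\Ext^2(E,E)_0=0$, then $\G_d$ is smooth of dimension $\dim U+\rho$ at $\ell$.
\end{lem}

\begin{proof}
A first order deformation of $\ell$ that leaves $E$ constant comes from a deformation of the subspace $V^\vee\subset H^0(E)$. This gives the first statement. Under the further hypotheses, \eqref{num} yields $\dim T_\ell\G_d\le\dim U+\rho$.
\end{proof}

Suppose that $\ell$ is base point free and defines $f:C\to\PP^r$, and let $\T=f^*T_{\PP^r}$. By the Euler sequence, the Petri kernel of $\ell+D$ is $H^0(\T^\vee\otimes K_C(-D))$, and $\chi(\T)=\rho(\ell)+n^2-1$. Hence
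\begin{equation}\label{petri}
p(\ell+D)=h^0(\T(D))-(n^2-1)-\rho(\ell)-r\deg D.
\end{equation}
Vector fields on $\PP^r$ show that $h^0(\T(D))\ge n^2-1$.

\begin{lem}\label{pencil}
A base point free pencil of degree $d$ on $C$ fails to be semistable if and only if it is the moving part of the restriction of a pencil in some system $|L|$ on $S$ with $2L\cdot H<\delta m$. In that case $L$ can be chosen so that $L\cdot(C-L)\le d\le L\cdot C$.
\end{lem}

\begin{proof}
Such a pencil in $|L|$ gives a nonzero map $\OO_S(-L)\to E^\vee$, which destabilizes $E^\vee$.

Conversely, an unstable $E$ fits in a sequence $0\to\OO_S(C-L)\to E\to I_W(L)\to0$ with $W$ finite and $2L\cdot H<\delta m$. Thus $d\ge L\cdot(C-L)$. A nonzero section in $V^\vee$ vanishes only on a fiber of $f$, so it is not a section of $\OO_S(C-L)$. Hence a basis of $V^\vee$ maps to independent sections $F_0,F_1$ of $\OO_S(L)$, and these remain independent on $C$ for reasons of degree. If $f(x)=[\lambda_0:\lambda_1]$, then $\lambda_0F_0+\lambda_1F_1$ vanishes at $x$. So $f=[-F_1:F_0]$ and $d\le L\cdot C$.
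\end{proof}

\section{A cohomology bound for families of sheaves}

In this section a \emph{family} is a flat family of torsion free sheaves of rank $n$ on $S$, with fixed determinant, over a smooth irreducible variety. Its \emph{corank} is the codimension of the image of the Kodaira--Spencer map in $\Ext^1(G,G)_0$ at a general member $G$. A sheaf is \emph{normalized} if its determinant is $\OO_S(b)$ with $0\le b<n$. We shall prove the following.

\begin{thm}\label{bound}
There are constants $t_1$ and $c_1$ with the following property. Consider a family of normalized semistable sheaves of corank $k$, and an integer $t\ge t_1$ with $\chi(G(t))\ge0$. Then the general member satisfies $h^1(G(t))\le c_1(k+1)$.
\end{thm}

The point is that $c_1$ depends on neither $t$ nor $\Delta$. We use three standard facts.
\begin{enumerate}
\item[(a)] (Le Potier--Simpson and the tensor product theorem \cite[\S\S3.1, 3.3]{HL}.) If $G,G'$ are torsion free of bounded rank and $\mu_{\max}(G')-\mu_{\min}(G)$ is bounded above, then $\dim\operatorname{Hom}(G,G')$ is bounded. By Serre duality, so is $\ext^2(G',G)$.
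\item[(b)] (Grauert--M\"ulich \cite[\S3.1]{HL}.) If $G$ is semistable of rank $n$, the Harder--Narasimhan slopes of its restriction to a general member of $|H|$ are $\mu(G)+O(1)$.
\item[(c)] (\cite[\S6.A]{HL}.) The quotients of length $l$ of a bundle of rank $n$ form a scheme of dimension at most $l(n+1)$.
\end{enumerate}
Let $M(\Delta)$ be the moduli space of Gieseker semistable sheaves of rank $n$, determinant $\OO_S(b)$ and discriminant $\Delta$.

\begin{thm}[Gieseker--Li \cite{GL}, O'Grady \cite{OG}; see {\cite[Chapter 9]{HL}}]\label{moduli}
There are constants $\Delta_0$ and $\epsilon>0$ such that the following holds for $\Delta\ge\Delta_0$.
\begin{enumerate}
\item $M(\Delta)$ is irreducible of dimension $e(\Delta)$. Its general member is a stable bundle $G$ with $\Ext^2(G,G)_0=0$.
\item Every irreducible closed set $Z\subset M(\Delta)$ with $\dim Z\ge(1-\epsilon)\Delta$ contains an irreducible locally closed set of dimension at least $\dim Z-(n-1)$ whose members are stable and not locally free.
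\end{enumerate}
\end{thm}

Part (2) combines three results of \cite[\S\S9.1--9.2]{HL}: such a set $Z$ meets the locus of sheaves that are not locally free; it does so in codimension at most $n-1$; and the sheaves that are not slope stable have at most $(1-\frac1{2n})\Delta+O(1)$ moduli.

\begin{lem}\label{RR}
There is a constant $t_1$ such that every normalized semistable $G$ satisfies, for $t\ge t_1$,
$$h^2(G(t))=0\qquad\text{and}\qquad h^1(G(t)),\ h^1(G\otimes K_S(t))\ \le\ \Delta/2n+O(1).$$
\end{lem}

\begin{proof}
The vanishing of $h^2$ follows by comparing slopes. By (b) we may choose $t_1$ so that $H^1(G(t)|_\Gamma)=0$ for $t\ge t_1$ and general $\Gamma\in|H|$. Then $h^1(G(t))$ is nonincreasing for $t\ge t_1$. By (a) and Riemann--Roch, $h^1(G(t_1))=-\chi(G(t_1))+O(1)=\Delta/2n+O(1)$. The same argument applies to $G\otimes K_S$.
\end{proof}

\begin{lem}\label{stable}
Fix $\alpha\ge0$. If the general member $G$ of a family is not stable and has $\mu_{\max}(G)-\mu_{\min}(G)\le\alpha$, then the corank is at least $\Delta/2n-O(1)$. The implied constant also depends on $\alpha$.
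\end{lem}

\begin{proof}
A dominant \'etale base change does not affect the corank. After such a change there is a flat family of sequences $0\to G_1\to G\to G_2\to0$, where $G_i$ is torsion free of rank $n_i>0$ and $\mu(G_1)\ge\mu(G)$. All Harder--Narasimhan slopes of $G_1$ and $G_2$ are $\mu(G)+O(1)$.

Kodaira--Spencer classes lie in the kernel of $\Ext^1(G,G)\to\Ext^1(G_1,G_2)$. The cokernel of this map has dimension at most $\ext^2(G_2,G)+\ext^2(G_1,G_1)$, which is $O(1)$ by (a). So the corank is at least $-\chi(G_1,G_2)-O(1)$.

Let $\xi=c_1(G_2)/n_2-c_1(G_1)/n_1$ and $u_i=c_1(G_i)^2/2n_i-\operatorname{ch}_2(G_i)$. Then
$$\frac{\Delta}{2n}=u_1+u_2-\frac{n_1n_2}{2n}\xi^2,\qquad
-\chi(G_1,G_2)=n_2u_1+n_1u_2-\frac{n_1n_2}{2}\,\xi\cdot(\xi-K_S)+O(1).$$
Since $\xi\cdot H=O(1)$, the Hodge index theorem gives $\xi^2\le O(1)$ and $|\xi\cdot K_S|\le-\xi^2/2+O(1)$. Together with Bogomolov's inequality for the Harder--Narasimhan factors of $G_i$, it also gives $u_i\ge-O(1)$. Therefore
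$$-\chi(G_1,G_2)\ \ge\ u_1+u_2-\frac{n_1n_2}{4}\xi^2-O(1)\ \ge\ \frac{\Delta}{2n}-O(1).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
Take $t_1$ from Lemma \ref{RR}. If the general member is not stable, then $\Delta=O(k+1)$ by Lemma \ref{stable}, and Lemma \ref{RR} gives the result. Otherwise the image of the family in $M(\Delta)$ has dimension at least $e(\Delta)-k$.

By Theorem \ref{moduli}(1) there is a constant $c_0$ with $\dim M(\Delta)\le e(\Delta)+c_0$ for all $\Delta$. For an irreducible locally closed set $Z\subset M(\Delta)$ of stable sheaves, put
$$k(Z)=e(\Delta)+c_0-\dim Z\ \ge\ 0.$$
It suffices to find a constant $c\ge2$ such that $h^1(G(t))\le c(k(Z)+1)$ for general $G\in Z$, whenever $t\ge t_1$ and $\chi(G(t))\ge0$. If $\Delta<\Delta_0$ or $\dim Z<(1-\epsilon)\Delta$, then $\Delta=O(k(Z)+1)$, so Lemma \ref{RR} provides a constant $c$ for these cases. We show by induction on $\Delta$ that the same $c$ works in the remaining cases.

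Let $Y\subset\overline Z$ be given by Theorem \ref{moduli}(2). After shrinking $Y$, the length $l\ge1$ of $G^{\vee\vee}/G$ is constant, and $G\mapsto G^{\vee\vee}$ is a morphism from $Y$ onto a locally closed set $Z'\subset M(\Delta-2nl)$ of stable bundles. By (c) its general fiber has dimension $l(n+1)-\phi$ for some $\phi\ge0$. Since $\dim Y\ge\dim Z-(n-1)$, we get
$$k(Z')\le k(Z)-(l-1)(n-1)-\phi.$$
Let $G\in Y$ be general. We have $\chi(G^{\vee\vee}(t))\ge l>0$, so $h^1(G^{\vee\vee}(t))\le c(k(Z')+1)$ by induction.

Suppose first that $l=1$ and $\phi=0$. Then $G$ is the kernel of a general quotient of $G^{\vee\vee}$ of length one. The bundle $G^{\vee\vee}(t)$ has a nonzero section, and its image in a general such quotient is nonzero. Hence $h^1(G(t))=h^1(G^{\vee\vee}(t))\le c(k(Z)+1)$.

In every other case, $k(Z)-k(Z')\ge\max\{l-1,1\}\ge l/2$. Thus
$$h^1(G(t))\le c(k(Z')+1)+l\le c(k(Z)+1).$$
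In both cases the bound passes from $Y$ to the general member of $Z$ by semicontinuity.
\end{proof}

\section{Non-existence of excess semistable series}

We first show that a general semistable series has $H^1(E)=0$. Theorem \ref{bound} says that $h^1(E(-t))$ is at most a constant times $h^1(E)+1$. On the other hand, we will see that $h^1(E(-t))$ is convex in $t$, so it grows linearly unless $h^1(E)=0$.

\begin{prop}\label{vanish}
There is a constant $c$ with the following property. Let $T\ge1$ be an integer and $d\le g-cTm$. Let $Z$ be a component of $\G^{ss}_d$ whose general member has $H^0(A(-T))=0$. Then $H^1(E)=0$ for the general member of $Z$.
\end{prop}

\begin{proof}
For general $\ell\in Z$, put $h(t)=h^1(E(-t))=h^1(E^\vee\otimes K_S(t))$. There is an exact sequence
$$H^0(A\otimes K_S(t))\to H^1(E^\vee\otimes K_S(t))\to V\otimes H^1(K_S(t)).$$
Fix $a_0\ge1$ such that $a_0H-K_S$ is very ample and $H^1(\OO_S(j))=0$ for $j\ge a_0$. Let $T'=T+a_0$. Since $H^0(A(-T))=0$, the sequence gives
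\begin{equation}\label{h0}
h(-T')=0,\qquad h(0)\le h^0(A(a_0))+O(1)\le T'\delta m+O(1).
\end{equation}

Let $\nu$ be a large integer, to be chosen below independently of $c$, $m$ and $T$. Given $\nu$, take $c$ so large that the inequalities $0<d\le g-cTm$ force
$$2\nu T'\le m/2n\qquad\text{and}\qquad\chi(E(-t))\ge\chi(E)-t\delta m\ge0\quad\text{for }0\le t\le2\nu T'.$$
This is possible by \eqref{num}. We have $\dim Z\ge\dim U+\rho$. By Lemma \ref{tangent} and \eqref{num}, the Kodaira--Spencer map at a general point of $Z_{\rm red}$ therefore has rank at least $e(\Delta)-nh(0)$. Its target has dimension $e(\Delta)+O(1)$ by (a), so its corank is at most $nh(0)+O(1)$. Theorem \ref{bound}, applied to the normalized twist of $E$, gives
\begin{equation}\label{upper}
h(t)\le c_2\,(h(0)+1)\qquad\text{for }0\le t\le2\nu T',
\end{equation}
where $c_2$ is independent of $\nu$.

Let $\Gamma\in|H|$ be general, and let $\pi:\Gamma\to\PP^1$ be the map of degree $\delta$ given by two general sections of $\OO_S(1)$. By (b), $H^1(E(-t)|_\Gamma)=0$ for $t\le m/n-O(1)$. So $P=\pi_*(E|_\Gamma)$ is a sum of $n\delta$ line bundles, each of degree at least $m/n-O(1)$. For $t\le m/2n$, let $W_t\subset H^0(P(-t))$ be the image of $H^0(E(-t))$. Its codimension is
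$$w(t)=h(t+1)-h(t),$$
and $H^0(\OO_{\PP^1}(1))\cdot W_t\subset W_{t-1}$. Call $t$ \emph{good} if $W_t$ generates $P(-t)$ at a general point of $\PP^1$.

If $t$ is good, then so is $t-1$. In that case $W_{t-1}$ surjects onto a general fiber of $P(1-t)$, and the kernel contains a copy of $W_t$. Thus $\dim W_{t-1}\ge\dim W_t+n\delta$, which means that $w(t-1)\le w(t)$.

If $t$ is not good, then $W_t$ is contained in a proper subbundle of $P(-t)$. Some summand of $P(-t)$ injects into the quotient, so $w(t)\ge m/3n$.

Suppose that $\nu T'$ is not good. Then no $t$ with $\nu T'\le t<2\nu T'$ is good, so $h(2\nu T')\ge\nu T'm/3n$. For large $\nu$ this contradicts \eqref{h0} and \eqref{upper}. Hence $\nu T'$ is good, and $w(t)$ is nondecreasing for $t\le\nu T'$. Since $h(-T')=0$, it follows that $h(0)\le T'w(0)$ and
$$h(\nu T')\ge h(0)+\nu T'w(0)\ge(\nu+1)\,h(0).$$
If $\nu\ge2c_2$, this is compatible with \eqref{upper} only when $h(0)=0$.
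\end{proof}

Let $\G^\circ_d\subset\G^{ss}_d$ be the open set where $E$ is stable and $H^1(E)=0$.

\begin{thm}\label{upperthm}
There are constants $c$ and $\Delta_1$ with the following property. Let $Z$ be a component of $\G^{ss}_d$. Assume either that $\rho<0$, or that $d\le g-cm$ and the general member of $Z$ is complete.
\begin{enumerate}
\item If $\Delta<\Delta_1$, then $\dim Z<\dim U$.
\item If $\Delta\ge\Delta_1$, then $Z$ is the closure of $\G^\circ_d$ in $\G^{ss}_d$, and $\G_d$ is smooth of dimension $\dim U+\rho$ at its general point.
\end{enumerate}
\end{thm}

\begin{proof}
We check that Proposition \ref{vanish} applies. If $T<m$ and $H^0(A(-T))\ne0$, then $h^0(A)\ge h^0(\OO_S(T))\ge\binom{T+2}{2}$. For complete series we can therefore take $T=n$. If $\rho<0$, then $\Delta=O(m)$ by \eqref{num}, and Lemma \ref{RR} gives
$$h^0(A)\le n+h^1(E^\vee)=n+h^1(E\otimes K_S)=O(m).$$
So we can take $T=O(\sqrt m)$, and $d<rg/n+r\le g-cTm$ for large $m$. In both cases $H^1(E)=0$ for the general member of $Z$.

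By Lemma \ref{tangent}, (a) and \eqref{num}, we now have $\dim Z\le\dim U+\rho+O(1)$. If $\Delta$ is bounded, then $\rho=-r\kappa m/2+O(1)$. This proves (1).

As in the proof of Proposition \ref{vanish}, the family of bundles on $Z$ has corank $O(1)$. Take $\Delta_1\ge\Delta_0$ large. For $\Delta\ge\Delta_1$, Lemma \ref{stable} shows that the general member is stable, so $Z$ meets $\G_d^\circ$. By Theorem \ref{moduli}(1), the stable bundles $E$ with these invariants and with $H^1(E)=0$ are parametrized by an irreducible variety. The $n$-dimensional subspaces of $H^0(E)$ form a Grassmann bundle over it, and the open set where the determinant defines a smooth curve maps onto $\G^\circ_d$. Hence $\G^\circ_d$ is irreducible, and its general member has $\Ext^2(E,E)_0=0$. Lemma \ref{tangent} gives (2).
\end{proof}

\section{Existence of semistable series}

In this section we prove the following.

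\begin{thm}\label{exist}
There is a constant $\Delta_2$ such that, whenever $\Delta\ge\Delta_2$, the scheme $\G^{ss}_d$ has a point $\ell$ at which it is smooth of dimension $\dim U+\rho$ and $p(\ell)=\max\{0,-\rho\}$. If $d\le g+r$, then $\ell$ can be chosen complete.
\end{thm}

\subsection{Preliminaries}

We use limits of sections in the following form. Let $u:\mathcal A\to\mathcal B$ be a map of coherent sheaves that are flat, with proper support, over a disc with coordinate $s$. The kernel of the map of direct images is a saturated free submodule. So for small $s\ne0$, the dimension of $\ker H^0(u_s)$ equals the dimension of the space of sections of $\mathcal A_0$ that extend to sections of $\ker u$. We call that space the \emph{limit kernel}.

Let $\ell$ be base point free and let $D=x_1+\dots+x_t$ be reduced. Near $\ell+D$, choose a frame $v_0,\dots,v_r$ of the universal space $V$ such that $v_0$ has a simple zero at each $x_i$. This zero deforms to a point $z_i$ on each nearby curve. Using a local trivialization of the line bundle, we obtain functions
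$$e_i=(v_1(z_i),\dots,v_r(z_i))$$
with values in $\CC^r$. A series near $\ell+D$ is base point free exactly when every $e_i$ is nonzero.

The Petri kernel of $\ell+D$ is the space $H^0(\T^\vee\otimes K_C(-D))$ of relations $\sum v_j\omega_j=0$. The values $\omega_1(x_i),\dots,\omega_r(x_i)$ are coordinates on the fiber of $\T^\vee\otimes K_C(-D)$ at $x_i$.

\begin{lem}\label{smoothing}
Let $\ell_s$ be an arc with $\ell_0=\ell+D$. Suppose that $e_i(\ell_s)$ is not identically zero, and let $(\varepsilon_{i1},\dots,\varepsilon_{ir})$ be its leading coefficient. Then every element of the limit of the Petri kernels satisfies $\sum_{j\ge1}\varepsilon_{ij}\omega_j(x_i)=0$.
\end{lem}

\begin{proof}
Evaluate the relation $\sum v_j\omega_j=0$ at $z_i(s)$, and take the leading coefficient in $s$.
\end{proof}

\subsection{Determinantal curves}

For each residue class of $m$ modulo $n$, fix integers $b_1,\dots,b_n$ with $\sum b_i\equiv m\pmod n$, so far apart that $H^1(\OO_S(b_i-b_j))=0$ for $i\ne j$. Write $m=na+\sum b_i$ and $a_i=a+b_i$. Let $\tau=\lfloor\kappa a/2\rfloor-c_3$, where the constant $c_3$ will be chosen in \eqref{count}. Thus $n\tau=\kappa m/2+O(1)$.

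For $1\le k\le n$, the determinant of a general map $\Phi:\OO_S^k\to E=\bigoplus_{i\le k}\OO_S(a_i)$ defines a smooth curve $C$, by Bertini's theorem. The line bundle $A=\coker\Phi^\vee$ has $h^0(A)=k$, since $H^0(E^\vee)=H^1(E^\vee)=0$. Let $\T$ be the pullback of the tangent bundle under $C\to\PP^{k-1}$.

\begin{prop}\label{rigid}
Let $0\le2j\le\tau$. Let $D$ be a divisor of degree $k\tau$ supported at general points of $C$, with multiplicity two at $j$ of them and multiplicity one at the others. Then $h^0(\T(D))=k^2-1$.
\end{prop}

\begin{proof}
For any $\Phi$ with $\det\Phi\ne0$, the sheaf $E\otimes A$ is a quotient of $\mathcal Hom(\OO_S^k,E)$. The formula $\Psi\mapsto\tr(\adj(\Phi)\Psi)$ induces a map $E\otimes A\to\det E|_C$. When $C$ is smooth, its kernel is $\T$, by the exact sequence
$$0\to\OO_C\to A^{k}\to E\otimes A\to\det E|_C\to0.$$
For $D$ in the smooth locus of $C$, consider the induced map
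$$\alpha:H^0(E\otimes A(D))\to H^0(\det E|_C(D)).$$
The pairs $(\Phi,D)$ with the given multiplicities form an irreducible family, on which $\dim\ker\alpha$ is upper semicontinuous. So it suffices to find one pair with $\dim\ker\alpha\le k^2-1$. This is trivial for $k=1$, and we proceed by induction.

\emph{Step 1: a block diagonal matrix.} Write $E=E'\oplus\OO_S(a_k)$, and let $\Phi_0=\Phi'\oplus\varphi$ with $\Phi'$ and $\varphi$ general. Their determinants define smooth curves $C'$ and $C''$ that meet transversally in a finite set $\Sigma$. Put $A'=\coker\Phi'^\vee$ and $B'=\coker\Phi'$. We take $D=D'+D''$, where $D''\subset C''$ has degree $\tau$ and general support and includes the $j$ double points. The divisor $D'\subset C'$ will consist of $(k-1)\tau$ general points.

The source of $\alpha$ is a sum of two diagonal blocks and the two off-diagonal blocks
$$X=H^0(C'',E'(D'')),\qquad Y(D')=H^0(C',A'(a_k)(D')).$$
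Let $\overline X$ and $\overline Y(D')$ be their images in $B'|_\Sigma$ and $A'(a_k)|_\Sigma$. We identify both targets with $\CC^\Sigma$. The kernels of the two restriction maps are $H^0(\OO_{C''}(D''))^{k-1}$ and $H^0(A'(D'))$. Each has dimension $k-1$, because the points are general, $\tau=O(a)$, and $h^1(\OO_{C''})$ and $h^1(A')$ grow quadratically in $a$.

By the choice of the $b_i$, all elements of $H^0(C'',E')$ and of $Y(0)$ are represented by global matrix entries on $S$. In particular,
$$\dim\overline X\le\sum_{i<k}h^0(\OO_S(a_i))+(k-1)\tau,\qquad \dim\overline Y(0)\le(k-1)h^0(\OO_S(a_k)).$$
Moreover $|\Sigma|=\sum_{i<k}a_ia_k\delta$, and $h^0(\OO_S(a_i))+h^0(\OO_S(a_k))=a_ia_k\delta-\kappa a+O(1)$. We can therefore choose $c_3$ so that
\begin{equation}\label{count}
\dim\overline X+\dim\overline Y(0)+(k-1)\tau\le|\Sigma|.
\end{equation}

\emph{Step 2: a choice of off-diagonal entries.} We claim that there are $x\in H^0(E')$ and $y\in H^0(\OO_S(a_k))^{k-1}$ such that, for general $D'$, the map
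$$\beta:\overline X\oplus\overline Y(D')\to\CC^\Sigma,\qquad(x',y')\mapsto xy'+x'y$$
has a kernel of dimension one. Products are taken pointwise.

As $\varphi$ varies, the monodromy group of $\Sigma$ is the full symmetric group \cite[III.1]{ACGH}. The same holds as $(\varphi,D'')$ varies, since the divisors $D''$ on a given $C''$ form an irreducible family. So subsets of $\Sigma$ of equal size impose the same number of conditions on $\overline X$. It follows that any $\dim\overline X$ points of $\Sigma$ impose independent conditions on $\overline X$. The corresponding statement holds for $\overline Y(0)$.

Choose $x$ with nonzero image in $B'$ at every point of $\Sigma$. Choose $y$ whose image in $\overline Y(0)$ vanishes at exactly $\dim\overline Y(0)-1$ points. Suppose that $y'\in\overline Y(0)$ and $xy'+x'y=0$. Then $y'$ vanishes at those points, so $y'=\lambda y$. Next, $x'+\lambda x$ vanishes at all the other points of $\Sigma$, so it is zero by \eqref{count}. This proves the claim with $0$ in place of $D'$.

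Now add the points of $D'$ one at a time, and let $D_1$ be the part already added. If $H^1(A'(a_k)(D_1))\ne0$, a further general point does not change $Y(D_1)$. Otherwise, the spaces $Y(D_1+z_i)$ span $Y(D_1+z_1+\dots+z_q)$ for general points $z_i$, and the latter surjects onto $\CC^\Sigma$ for large $q$. The map $\beta$ is not yet surjective, by \eqref{count}. Hence a general point raises its rank, while raising the dimension of its source by at most one. In both cases the kernel is unchanged, and the claim follows.

\emph{Step 3: the limit.} Put
$$\Phi_s=\begin{pmatrix}\Phi'&sx\\ sy&\varphi\end{pmatrix},$$
and extend $D$ to divisors $D_s$ with the same multiplicities. Let $\sigma$ belong to the limit kernel of the maps $\alpha_s$. Since $\adj\Phi_0=\varphi\adj\Phi'\oplus\det\Phi'$, the equation $\alpha_0(\sigma)=0$ says that the first diagonal block of $\sigma$ lies in the kernel of $\alpha$ for $(\Phi',D')$, and that the second is zero. By induction, the diagonal blocks range over a space of dimension at most $(k-1)^2-1$.

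Let $x',y'$ be the off-diagonal blocks of $\sigma$, and let $z\in\Sigma$. Near $z$, lift an extension of $\sigma$ to a family of matrices $\Psi_s$. Then $\tr(\adj(\Phi_s)\Psi_s)$ is a holomorphic multiple of $\det\Phi_s$. Choose bases, compatible with the blocks, in which $\Phi_0(z)=\operatorname{diag}(1,\dots,1,0,0)$. At $z$, modulo $s^2$, we have
$$\det\Phi_s\equiv0,\qquad \tr(\adj(\Phi_s)\Psi_s)\equiv-s\,\bigl(x(z)y'(z)+x'(z)y(z)\bigr).$$
So the image of $(x',y')$ lies in $\ker\beta$. By Steps 1 and 2, the pairs $(x',y')$ range over a space of dimension at most $2(k-1)+1$. The limit kernel thus has dimension at most
$$(k-1)^2-1+2(k-1)+1=k^2-1.\qedhere$$
\end{proof}

\subsection{Smoothing base points}

We first replace the split bundle by a stable and unobstructed one.

\begin{prop}\label{start}
There is a complete, base point free series $\ell_1$ on a curve in $U$ with the following properties.
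\begin{enumerate}
\item $E_{\ell_1}$ is stable and $\Delta(E_{\ell_1})=O(1)$.
\item The scheme of linear series is smooth of dimension $\dim U+\rho(\ell_1)$ at $\ell_1$.
\item $h^0(\T(D))=n^2-1$ for general effective $D$ of any degree up to $\kappa m/2-O(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F=\bigoplus\OO_S(b_i)$, and let $F'\subset F$ have colength $j$, so that $\Delta(F')=\Delta(F)+2nj$. Place $F'$ in a flat family with fixed determinant that is versal at every point, for instance over an open set in a Quot scheme with fixed determinant. We may assume that $\mu_{\max}-\mu_{\min}$ is at most its value for $F$ on all members. At each point, the dimension of the base falls short of that of its tangent space by at most $\ext^2_0$. By (a), this is bounded independently of $j$. So a reduced component through $F'$ has bounded corank.

By Lemma \ref{stable}, we can fix a constant $j$ such that the general member of this component is stable and $\Delta(F')\ge\Delta_0$. By versality the component dominates the moduli space. Theorem \ref{moduli}(1) now shows that $F'$ deforms to a stable bundle with $\Ext^2_0=0$. The sheaves $F'$ form a bounded family, so $H^1(F'(a))=0$ when $m$ is large.

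Let $\ell$ be the series of a general map $\Phi:\OO_S^n\to F(a)$, and let $D_0$ consist of $j$ general points of its curve $C$. By \eqref{base}, $E_{\ell+D_0}=F'(a)$ for some $F'$ as above. Deform it along an arc to stable bundles $E_s$ with $\Ext^2(E_s,E_s)_0=0$. Since $H^1(F'(a))=0$, the map $\Phi$ extends to maps $\OO_S^n\to E_s$. Their cokernels form a flat deformation of a line bundle on $C$, so they are line bundles on smooth curves. We obtain an arc of series $\ell_s$ with $\ell_0=\ell+D_0$ and $E_{\ell_s}=E_s$.

For small $s\ne0$, the series $\ell_s$ is base point free because $E_s$ is locally free. It is complete by semicontinuity, and it satisfies (1). It satisfies (2) by Lemma \ref{tangent}.

For (3), let $D\subset C$ be general of degree $n\tau-2j$, and extend it to divisors $D_s$. By Proposition \ref{rigid},
$$h^0(\T(2D_0+D))=h^0(\T(D_0+D))=n^2-1.$$
By duality, the Petri kernel of $\ell+D_0+D$ surjects onto the sum of the fibers of $\T^\vee\otimes K_C(-D_0-D)$ at the points of $D_0$. So the $j$ conditions that Lemma \ref{smoothing} imposes at these points, for the arc $\ell_s+D_s$, are independent. Using \eqref{petri} and $\rho(\ell_s)=\rho(\ell)+nj$, we find
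$$p(\ell_s+D_s)\le-\rho(\ell)-r(j+\deg D)-j=-\rho(\ell_s)-r\deg D.$$
By \eqref{petri} again, $h^0(\T_s(D_s))=n^2-1$. This passes to general divisors of the same or smaller degree. Take $\ell_1$ to be $\ell_s$ for a small $s\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $d_1$ be the degree of $\ell_1$, and let $\rho_1=\rho(\ell_1)=-r\kappa m/2+O(1)$. Take $\Delta_2\ge\Delta(E_{\ell_1})$, so that $d=d_1+t$ with $t\ge0$ and $\rho=\rho_1+nt$. Let $D=x_1+\dots+x_t$ be general.

Near $\ell_1+D$, the zero scheme of $e_1,\dots,e_t$ in $\G_d$ parametrizes series of degree $d_1$ together with $t$ points. By Proposition \ref{start}(2), it is smooth of dimension
$$\dim U+\rho_1+t=\dim U+\rho-rt.$$
It is cut out by $rt$ equations in a scheme of dimension at least $\dim U+\rho$. Therefore $\G_d$ is smooth of dimension $\dim U+\rho$ at $\ell_1+D$, and the entries of the $e_i$ are part of a system of local coordinates.

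We can thus choose an arc through $\ell_1+D$ along which the leading coefficients $\varepsilon_1,\dots,\varepsilon_t$ are general. Let $\ell$ be a nearby point of this arc. It is base point free. The sheaf $E_{\ell_1+D}$ has finite colength in a stable bundle, so it is stable, and hence so is $E_\ell$. If $d\le g+r$, then $\ell_1+D$ is complete, and so is $\ell$. Since $p(\ell)\ge\max\{0,-\rho\}$, it remains to prove the reverse inequality.

Let $\mathcal E=\T^\vee\otimes K_C$ be the bundle attached to $\ell_1$. By Lemma \ref{smoothing}, $p(\ell)$ is at most the dimension of the space of sections of $\mathcal E$ that vanish at every $x_i$ and whose derivative at $x_i$ is killed by $\varepsilon_i$. This space shrinks as $t$ grows, so we may assume that
$$t\le\lceil-\rho_1/n\rceil=\frac rn\cdot\frac{\kappa m}{2}+O(1).$$
Since $r<n$, Proposition \ref{start}(3) applies to $D$. Then \eqref{petri} gives $h^0(\mathcal E(-D))=-\rho_1-rt$.

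Impose the $t$ conditions on derivatives in turn. We claim that each lowers the dimension by one, as long as the dimension is positive. Let $\Lambda$ be the space of sections that vanish at the points other than $x_i$ and satisfy the first $i-1$ conditions. The point $x_i$ is general with respect to $\Lambda$. Suppose that the $i$th condition has no effect for general $\varepsilon_i$. Then every section in $\Lambda$ that vanishes at a general point vanishes there to second order.

Let $\sigma_z\in\Lambda$ be a local family with $\sigma_z(z)=0$. Differentiating this identity shows that $d\sigma_z/dz$ also vanishes at $z$. So the kernel of evaluation at a general point $z$ is a constant subspace of $\Lambda$, and it must be zero. This proves the claim. We conclude that $p(\ell)\le\max\{0,-\rho_1-rt-t\}=\max\{0,-\rho\}$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{B}]
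Choose $c$ as in Theorem \ref{upperthm}, and large enough that the lower bound on $d$ gives $\Delta\ge\max\{\Delta_1,\Delta_2\}$. The complete semistable series form an open set of $\G_d$. It contains the point $\ell$ of Theorem \ref{exist}. By Theorem \ref{upperthm}(2), it is irreducible and generically smooth of dimension $\dim U+\rho$.

At $\ell$ the Petri map has maximal rank, so the fiber of $\G_d\to U$ has a tangent space of dimension $\max\{\rho,0\}$. Thus $\G_d\to U$ is a submersion at $\ell$ if $\rho\ge0$, and an immersion if $\rho\le0$. This gives the codimension of the image.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If $\rho<0$, then every component of $\G^{ss}_d$ has dimension less than $\dim U$, by Theorem \ref{upperthm}. If $\rho\ge0$, then $\Delta\ge r\kappa m$ by \eqref{num}. So Theorem \ref{exist} gives a point at which $\G^{ss}_d\to U$ is a submersion. This proves (1).

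In case (2), Theorem \ref{B} applies. The series with a nonzero Petri kernel form a proper closed subset of an irreducible family of dimension $\dim U+\rho$. This subset meets a general fiber in dimension less than $\rho$, whereas every component of the fiber has dimension at least $\rho$. Outside the subset, the fiber is smooth of dimension $\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $S$ be a complete intersection surface of type $(a_1,\dots,a_{N-2})$ whose coefficients are algebraically independent over $\mathbb Q$. Then $K_S$ is ample, and $\Pic S=\mathbb Z\cdot[\OO_S(1)]$ by the Noether--Lefschetz theorem. Any two such surfaces are conjugate under an automorphism of $\CC$, so the same constants serve for all of them. Every section of $\OO_S(j)$ is the restriction of a form of degree $j$. Since $\rho=2d-g-2$, parts (1) and (2) follow from Theorem \ref{A}(1) and Lemma \ref{pencil}.

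For (3), the general $A\in Z$ has $h^0(A)=2$ \cite[IV.3]{ACGH}. Suppose that its Petri map is not injective. By the base point free pencil trick, $K_C\otimes A^{-2}$ is effective. Hence
$$2d-g-2\le\dim Z\le2g-2-2d,$$
so $d\le3g/4\le g-cm$. By Theorem \ref{A}(2) the pencil $|A|$ is not semistable, and Lemma \ref{pencil} applies.
\end{proof}

\begin{thebibliography}{ACGH}

\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of algebraic curves, Vol. I}, Springer, 1985.

\bibitem[AF]{AF} M. Aprodu and G. Farkas, Green's conjecture for curves on arbitrary K3 surfaces, \emph{Compos. Math.} 147 (2011).

\bibitem[Art]{Art} I. V. Artamkin, Deforming torsion-free sheaves on an algebraic surface, \emph{Math. USSR-Izv.} 36 (1991).

\bibitem[BL]{BL} A. Bayer and C. Li, Brill--Noether theory for curves on generic abelian surfaces, arXiv:1704.03546.

\bibitem[DM]{DM} R. Donagi and D. Morrison, Linear systems on K3-sections, \emph{J. Differential Geom.} 29 (1989).

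\bibitem[GK]{GK} S. Geiger and A. Kretschmer, On the Brill--Noether theory of sheaves on regular surfaces, arXiv:2609.06824.

\bibitem[GL]{GL} D. Gieseker and J. Li, Moduli of high rank vector bundles over surfaces, \emph{J. Amer. Math. Soc.} 9 (1996).

\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[HLU]{HLU} J. Hotchkiss, C. C. Lau and B. Ullery, The gonality of complete intersection curves, \emph{J. Algebra} 560 (2020).

\bibitem[KLM]{KLM} A. L. Knutsen, M. Lelli-Chiesa and G. Mongardi, Severi varieties and Brill--Noether theory of curves on abelian surfaces, arXiv:1503.04465.

\bibitem[Laz1]{Laz1} R. Lazarsfeld, Brill--Noether--Petri without degenerations, \emph{J. Differential Geom.} 23 (1986).

\bibitem[Laz2]{Laz2} R. Lazarsfeld, Lectures on linear series, in \emph{Complex algebraic geometry (Park City, 1993)}, Amer. Math. Soc., 1997.

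\bibitem[LC]{LC} M. Lelli-Chiesa, Stability of rank-3 Lazarsfeld--Mukai bundles on K3 surfaces, arXiv:1112.2938.

\bibitem[LV]{LV} H. Larson and S. Vemulapalli, Brill--Noether theory of smooth curves in the plane and on Hirzebruch surfaces, arXiv:2408.12678.

\bibitem[OG]{OG} K. O'Grady, Moduli of vector bundles on projective surfaces: some basic results, \emph{Invent. Math.} 123 (1996).

\bibitem[Rei]{Rei} I. Reider, Vector bundles of rank 2 and linear systems on algebraic surfaces, \emph{Ann. of Math.} 127 (1988).

\end{thebibliography}

\end{document}
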